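# Nesterov's method without convexity: convergence and the sharp damping threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded solution of $\ddot x+\frac3t\dot x+\nabla f(x)=0$ has finite length and converges when $f$ is real analytic, or $C^1$ and semialgebraic. No convexity is assumed. For tame $f$ with $\nu$-Hölder gradient and damping $\alpha/t$, bounded solutions converge if $\alpha>1+\frac2{1+\nu}$ and need not converge if $\alpha<1+\frac2{1+\nu}$. We also prove convergence of Nesterov's unmodified accelerated gradient method, with a small fixed step, on nonconvex tame $C^4$ functions.

## 1. Introduction

Nesterov's method [Ne] is

$$y_k=x_k+(1-a_k)(x_k-x_{k-1}),\qquad x_{k+1}=y_k-s\nabla f(y_k),\tag{1}$$

with $a_k\sim3/k$. Its continuous model [SBC] is the case $a(t)=3/t$ of

$$\ddot x+a(t)\dot x+\nabla f(x)=0,\qquad t\ge t_0>0.\tag{2}$$

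Łojasiewicz proved that bounded gradient trajectories of analytic functions converge. Whether solutions of (2) with $a=\alpha/t$ converge for nonconvex $f$ is stated as an open problem in [L] and [ALP].

### Previous results

* **Damping bounded below.** Convergence is known for constant damping, for analytic $f$ (Haraux–Jendoubi [HJ1]) and for Kurdyka–Łojasiewicz functions (Bégout–Bolte–Jendoubi [BBJ]). Boţ, Csetnek and László [BCL] treat $a=\alpha/t+c$ with $c>0$. The discrete results of László [L] and Josz–Lai–Li [JLL] keep the momentum away from $1$.
* **Vanishing damping without convexity.** Cabot, Engler and Gadat [CEG] treat dimension one. Haraux and Jendoubi [HJ2] treat $a\ge ct^{-\beta}$ for small $\beta$, assuming a Łojasiewicz inequality and that all critical points are global minimizers.
* **Convex $f$.** Convergence holds for $\alpha>3$ [ACPR] and for $\alpha=3$ (Jang–Ryu [JR]; see also [BFN]). Aujol, Dossal and Rondepierre [ADR] obtain rates faster than $t^{-2}$ under growth conditions and a flatness condition $\langle\nabla f(x),x-x^*\rangle\ge m(f(x)-f(x^*))$.
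* **Convex counterexamples.** Ryu [R] gives a $C^1$ example of infinite length at $\alpha=3$. Morteza [M] gives, for each $\alpha<3$, a $C^1$ example that escapes to infinity. The threshold $\alpha_\nu$ below also appears in his examples.

### New results

Call $f:\mathbb R^n\to\mathbb R$ *tame* if its restrictions to closed balls are definable in a polynomially bounded o-minimal structure. Real analytic and semialgebraic functions are tame.

For $0<\nu\le1$, let $\mathcal T_\nu$ be the class of tame functions with locally $\nu$-Hölder gradient. Let $\mathcal T_0$ be the class of locally Lipschitz tame functions. For $f\in\mathcal T_0$, equation (2) means that $\dot x$ is locally absolutely continuous and $-\ddot x-a\dot x$ lies in the Clarke subdifferential $\partial f(x)$ almost everywhere. Put

$$\alpha_\nu=1+\frac2{1+\nu}.$$

Our hypothesis on the damping is:

**(D)** There are $\beta\in[0,1]$ and $c_1,c_2>0$ with $c_1t^{-\beta}\le a(t)\le c_2t^{-\beta}$ for large $t$. If $\beta=1$, then also $\liminf_{t\to\infty} t\,a(t)>\alpha_\nu$.

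**Theorem 1.** Let $f\in\mathcal T_\nu$, $0\le\nu\le1$, and assume (D). Every bounded solution of (2) has finite length and converges to a critical point $x^*$. Moreover, for some $p>1+\beta$,

$$\tfrac12|\dot x(t)|^2+f(x(t))-f(x^*)=O(t^{-p}),\qquad\int_t^\infty|\dot x|=O\big(t^{-(p-1-\beta)/2}\big).$$

**Theorem 2.** Let $0\le\nu\le1$ and $a(t)=\alpha/t$.

1. If $0<\alpha<\alpha_\nu$, then for some $n$ and some $f\in\mathcal T_\nu$, equation (2) has a bounded solution that does not converge.
2. If $\alpha=\alpha_\nu$, then for some $f\in\mathcal T_\nu$ it has a bounded solution of infinite length.

The gradient of a tame $C^1$ function is Hölder on each ball, because its modulus of continuity is definable. The proof of Theorem 1 uses only one ball. Hence:

**Corollary 3.** Let $\alpha>0$. Bounded solutions of (2) with $a=\alpha/t$ converge for all tame $C^1$ functions if and only if $\alpha\ge3$.

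**Theorem 4.** Let $f$ be tame and $C^4$, and let $R>0$. There is $s_0=s_0(f,R)>0$ with the following property. Let $0<s\le s_0$, and let $a_k\in[0,1]$ satisfy (D) with $\nu=1$ and $\beta>0$. Then every solution $(x_k)_{k\ge-1}$ of (1) with $\sup|x_k|\le R$ has finite length and converges to a critical point $x^*$. Also $f(x_k)-f(x^*)\le Ck^{-p}$ for some $p>1+\beta$.

If $f$ is coercive and $x_{-1}=x_0$, these conclusions hold for all sufficiently small $s$, with no boundedness hypothesis.

Theorem 4 covers the standard momentum rules, for which $ka_k\to3$. The bound $s_0$ cannot depend only on the Lipschitz constant of $\nabla f$ (Remark 12). We do not decide point convergence in $\mathcal T_\nu$ at $\alpha=\alpha_\nu$, or for analytic $f$ when $1<\alpha\le2$.

### Method

The starting idea is due to Lai and Song [LS1, LS2]. To bound the diameter of a subgradient sequence, they project it onto the strata of a Lipschitz stratification. The stratum is chosen according to the current scale, with priority for lower dimensions, and descent is required only over blocks of time.

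We average the displacement from such a projection over logarithmic scales. After a small correction, this gives a vector field that replaces $x-x^*$ in the convex theory. A virial identity for this field forces the energy to drop over each window $[t,(1+\eta)t]$, and this bounds the distance travelled in the window.

## 2. Tools

We use cell decomposition, uniform finiteness and definable choice [DM], Nash's analytic embedding theorem [Na], and the following four results.

**(G) Growth dichotomy [DM].** A bounded definable curve $g(\varepsilon)$, $\varepsilon\downarrow0$, either vanishes near $0$ or satisfies
$$g=\varepsilon^b(c+o(1)),\qquad \varepsilon g'=\varepsilon^b(bc+o(1))$$
for some $b\ge0$ and $c\ne0$.

**(S) Lipschitz stratification** (a notion due to Mostowski; see [NV] and [P, Proposition 1.5]). Let $Z$ be compact and definable. Fix finitely many definable subsets of $Z$, one of which is a point. Then $Z$ has a finite partition into definable $C^1$ manifolds (strata) such that:

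* each given subset is a union of strata;
* the union $S_j$ of the strata of dimension at most $j$ is closed;
* if $j\ge1$ and $S_{j-1}\subset K\subset S_j$ with $K$ compact, every $\lambda$-Lipschitz vector field on $K$ tangent to the strata extends to a $C\lambda$-Lipschitz field on $Z$ tangent to the strata.

Here $C$ depends only on the stratification. The usual statement also involves the size of the field on the lowest skeleton, which is zero here because $S_0\ne\emptyset$.

**(F) Finiteness principle** (Fefferman–Shvartsman [FS, Theorem 1.1]). Let $F$ assign a nonempty compact convex subset of $\mathbb R^n$ to each point of a metric space. Suppose its restriction to every set of at most $2^n$ points has a $\lambda$-Lipschitz selection. Then $F$ has a $C_n\lambda$-Lipschitz selection, where $C_n$ depends only on $n$.

**(C) Chain rule [DDKL, Theorem 5.8].** If $f$ is locally Lipschitz and definable and $x$ is absolutely continuous, then for almost every $t$ we have $(f\circ x)'=\langle g,\dot x\rangle$ for all $g\in\partial f(x(t))$.

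## 3. An approximate Euler vector field

If $f$ is homogeneous of degree $1/\gamma$, the field $X=\gamma x$ satisfies $\langle\nabla f,X\rangle=f$. We construct a substitute for general $f$.

For $0<\varepsilon<1$, let $q(t)$ be $\log t/\log\varepsilon$ truncated to $[0,1]$, with $q(0)=1$.

**Theorem 5.** Let $B$ be a closed ball and $f:B\to\mathbb R$ be Lipschitz and definable. Let $U\subset\operatorname{int}B$ be a dense open definable set on which $f$ is $C^1$. Fix $\gamma\in(0,1]$ and $\eta>0$.

There is $\delta>0$ such that, for every small $\varepsilon>0$, some $X:B\to\mathbb R^n$ with Lipschitz constant bounded independently of $\varepsilon$ satisfies

$$|X|\le\varepsilon^\delta,\qquad\langle X(x)-X(y),x-y\rangle\le(\gamma+\eta)|x-y|^2,\tag{3}$$

$$\big|\langle\nabla f,X\rangle-q(|f|)f\big|\le\eta\big(|f|+\varepsilon+\varepsilon^\gamma|\nabla f|\big)\quad\text{on }U.\tag{4}$$

It suffices to prove this for $\eta<\gamma$, with $\eta$ multiplied in (3) and (4) by a constant depending only on $n$. Write $\varrho=\varepsilon^\gamma$ and $\Lambda=\log(1/\varepsilon)$. In this section, constants $C$ depend only on $f$ and $B$.

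### 3.1. Directions that can be corrected

Call $W:B\to\mathbb R^n$ *$\lambda$-admissible* if it is $\lambda$-Lipschitz and
$$|\langle\nabla f,W\rangle|\le\lambda(|f|+\varrho|\nabla f|)\quad\text{on }U.$$
For $x\in B$ and $r>0$, define a seminorm on $\mathbb R^n$ by

$$\|w\|_{x,r}=\inf\{\lambda+|W(x)-w|/r:\ W\text{ is }\lambda\text{-admissible}\}.$$

For $y\in B$ and $\ell\le r$ we have

$$\|w\|_{x,r}\le\frac{|w|}{\max(r,\varrho)},\qquad\|w\|_{x,r}\le\Big(1+\frac{|x-y|}r\Big)\|w\|_{y,r},\qquad\|w\|_{x,\ell}\le\frac r\ell\|w\|_{x,r}.\tag{5}$$

The first bound follows by taking $W=0$ or $W\equiv w$. The other two are immediate from the definition.

Apply (S) to $Z=\operatorname{graph}f\cup(B\times\{0\})$, compatibly with both pieces and with a point. Projection to $\mathbb R^n$ is bi-Lipschitz on each piece. The projected strata therefore form a finite family $\mathcal M$ of definable $C^1$ manifolds.

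Let $\Sigma_j$ be the projection of $S_j$. These sets are compact, and $\Sigma_n=B$. Put $d_j=\operatorname{dist}(\cdot,\Sigma_j)$ and $d_{-1}=\infty$.

**Lemma 6.** If $M\in\mathcal M$ has dimension $j$, $y\in M\setminus\Sigma_{j-1}$ and $w\in T_yM$, then $\|w\|_{y,r}\le C|w|/d_{j-1}(y)$ for all $r>0$.

*Proof.* The case $j=0$ is trivial. Otherwise lift $y$ and $w$ to a point $\tilde y$ and a tangent vector $\tilde w$ of the stratum over $M$. Then $|\tilde w|\le C|w|$.

By (S), the field equal to $\tilde w$ at $\tilde y$ and to $0$ on $S_{j-1}$ extends to a tangent field $(V,V'):Z\to\mathbb R^n\times\mathbb R$ with Lipschitz constant $\lambda\le C|w|/d_{j-1}(y)$.

Put $W(x)=V(x,f(x))$. Tangency gives $V'(x,0)=0$, and it gives $\langle\nabla f(x),W(x)\rangle=V'(x,f(x))$ on $U$. Thus $|\langle\nabla f,W\rangle|\le\lambda|f|$, and $W$ is $C\lambda$-admissible.

Also $|W(y)-w|\le\lambda|f(y)|$. If $f(y)\ne0$, add the $C\lambda$-admissible field $x\mapsto\frac{f(x)}{f(y)}(w-W(y))$. The resulting field equals $w$ at $y$. ∎

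### 3.2. Projection at scale $r$

For $y\in B$, let $j(y)=\min\{j:y\in\Sigma_j\}$. This function is lower semicontinuous. For $z\in\mathbb R^n$, choose, definably in $(z,r)$,

$$P_r(z)\in\operatorname*{argmin}_{y\in B}\big(|z-y|^2+10r^2j(y)\big).$$

Adding the minimality inequalities at two points shows that $P_r$ is monotone:
$$\langle P_r(z)-P_r(z'),z-z'\rangle\ge0.$$
If $x\in B$ and $|z-x|\le2r$, comparison with $y=x$ gives

$$|P_r(z)-x|\le Ar,\qquad A=2+\sqrt{4+10n}.\tag{6}$$

**Lemma 7.** There is a definable function $\Theta\ge0$ with $\sup_{x\in B}\int_0^\infty\Theta(x,r)\frac{dr}r\le C$ such that

$$\|P_r(z)-x\|_{x,r}\le\Theta(x,r)\qquad\text{whenever }x\in B,\ |z-x|\le2r.$$

*Proof.* For $M\in\mathcal M$ put
$$\vartheta_M(x,r)=\sup\{\operatorname{dist}(y-x,T_yM)/r:\ y\in M,\ |y-x|\le r\},$$
with $\sup\emptyset=0$. Where $\vartheta_M>0$, choose definably a point $y(x,r)$ attaining at least half the supremum. Put $u=(y-x)/r$, so that $|u|\le1$.

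Fix $x$. Apart from finitely many points, the domain of $u(x,\cdot)$ splits into intervals on which $u$ is $C^1$ with monotone coordinates. The number of intervals is bounded independently of $x$. Since $\partial_ry=u+r\partial_ru$ lies in $T_yM$, we have $\vartheta_M\le2r|\partial_ru|$. Hence
$$\int_0^\infty\vartheta_M(x,r)\,\frac{dr}r\le C.$$

Now let $j$ be minimal with $d_j(x)\le r$, and put $y=P_r(z)$. The minimum defining $y$ is at most $(9+10j)r^2$, so $y\in\Sigma_j$. There are two cases.

If $d_{j-1}(x)<2Ar$, then (5) and (6) give $\|y-x\|_{x,r}\le A\le2A^2r/d_{j-1}(x)$.

Otherwise $d_{j-1}(y)\ge d_{j-1}(x)/2>0$, so $y$ lies on some $M\in\mathcal M$ of dimension $j$. Split $y-x$ into its tangent and normal parts at $y$. Lemma 6 and (5) give
$$\|y-x\|_{x,r}\le Cr/d_{j-1}(x)+A\,\vartheta_M(x,Ar).$$

Since $d_{j-1}(x)>r$, in both cases we may take

$$\Theta(x,r)=C\sum_{i\ge0:\ d_i(x)>r}\frac r{d_i(x)}+A\sum_{M\in\mathcal M}\vartheta_M(x,Ar).$$

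Each term has a uniformly bounded integral against $dr/r$. ∎

### 3.3. Averaging over scales

Let $\phi_r$ be a standard mollifier supported in the ball of radius $r$. The map $\pi_r=P_r*\phi_r$ is monotone, and $|x-\pi_r(x)|\le Ar$ on $B$.

For $x,y\in B$ with $0<\ell=|x-y|\le r$,
$$\pi_r(x)-\pi_r(y)=\int\big(\phi_r(x-z)-\phi_r(y-z)\big)(P_r(z)-x)\,dz.$$
The kernel is supported in $|z-x|\le2r$ and has $L^1$ norm at most $C\ell/r$. By (5), (6) and Lemma 7,

$$|\pi_r(x)-\pi_r(y)|\le C\ell,\qquad\|\pi_r(x)-\pi_r(y)\|_{x,\ell}\le C\,\Theta(x,r).\tag{7}$$

Define

$$X^0(x)=\frac1\Lambda\int_\varrho^{\varepsilon^\eta}(x-\pi_r(x))\,\frac{dr}r.$$

This field is $C$-Lipschitz on $B$. For small $\varepsilon$, the bound on $x-\pi_r(x)$ and the monotonicity of $\pi_r$ give

$$|X^0|\le\varepsilon^\eta,\qquad\langle X^0(x)-X^0(y),x-y\rangle\le\gamma|x-y|^2.\tag{8}$$

We claim that for small $\varepsilon$ and all distinct $x,y\in B$, with $\ell=|x-y|$,

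$$\|X^0(x)-X^0(y)-q(\ell)(x-y)\|_{x,\ell}\le2\eta.\tag{9}$$

Split the integral for $X^0(x)-X^0(y)$ at $r=\ell$. The scales $r<\ell$ contribute a vector of length at most $2A\ell/\Lambda$. By (7) and Lemma 7, the scales $r\ge\ell$ contribute $\hat q\,(x-y)$ plus a vector of seminorm at most $C/\Lambda$, where
$$\hat q=(\min\{q(\ell),\gamma\}-\eta)_+.$$
Finally, $0\le q(\ell)-\hat q\le\eta+\Lambda^{-1}\log_+(\varrho/\ell)$. The first bound in (5) then gives $\|(q(\ell)-\hat q)(x-y)\|_{x,\ell}\le\eta+1/\Lambda$. This proves (9).

### 3.4. Finitely many points

**Lemma 8.** Let $h_1,\dots,h_m$ be bounded definable $C^1$ maps from a bounded open definable set $D$ to Euclidean spaces. There is $\delta>0$ such that, for small $\varepsilon$ and every $\mathbf x\in D$, some vector $\mathbf z$ with $|\mathbf z|\le\varepsilon^\delta$ satisfies

$$\big|Dh_i(\mathbf x)\mathbf z-q(|h_i(\mathbf x)|)h_i(\mathbf x)\big|\le\eta(|h_i(\mathbf x)|+\varepsilon)\quad\text{for all }i.$$

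*Proof.* Fix an integer $J\ge3/\eta$. The function $\tilde q=\lfloor Jq\rfloor/J$ is semialgebraic in $(\varepsilon,t)$ and is within $\eta/3$ of $q$. It therefore suffices to solve the inequalities with $(\tilde q,2\eta/3)$ in place of $(q,\eta)$.

Let $\omega(\varepsilon,\mathbf x)$ be the infimum of $|\mathbf z|$ over such solutions, truncated at $1$, with $\inf\emptyset=\infty$. Let $\omega(\varepsilon)=\sup_{\mathbf x}\omega(\varepsilon,\mathbf x)$. Choose a definable curve $\mathbf x(\varepsilon)$ with $\omega(\varepsilon,\mathbf x(\varepsilon))\ge\omega(\varepsilon)/2$, and put $\mathbf z=\varepsilon\mathbf x'(\varepsilon)$. By (G), $\mathbf z\to0$.

For $g=h_i\circ\mathbf x$ we have $Dh_i\,\mathbf z=\varepsilon g'$. If the exponent $b$ of $g$ in (G) is at most $1$, then $q(|g|)\to b$. If $b>1$ or $g\equiv0$, then $g$ and $\varepsilon g'$ are $o(\varepsilon)$. In all cases
$$\varepsilon g'-q(|g|)g=o(|g|+\varepsilon).$$
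So $\mathbf z$ is a solution for small $\varepsilon$, and $\omega(\varepsilon)\to0$. As $\omega$ is definable, (G) gives $\omega(\varepsilon)<\varepsilon^\delta$ for some $\delta>0$. ∎

### 3.5. Proof of Theorem 5

Put $N=2^n$. Apply Lemma 8 on $U^N$ to the maps $x_i-x_j$ and $f(x_i)$, obtaining an exponent $\delta_1$. Put $b=\varepsilon^{\delta_1}+\varepsilon^\eta$.

For $x\in U$, let $F(x)$ be the compact convex set of vectors $\xi$ with $|\xi|\le2Nb$ and

$$\big|\langle\nabla f(x),X^0(x)+\xi\rangle-q(|f(x)|)f(x)\big|\le5N\eta\big(|f(x)|+\varepsilon+\varrho|\nabla f(x)|\big).$$

We verify the hypotheses of (F). Take distinct $x_1,\dots,x_m\in U$ with $m\le N$. Let $z_1,\dots,z_m$ be given by Lemma 8, repeating points if $m<N$. Put $D_i=z_i-X^0(x_i)$. Then $|D_i|\le b$. By Lemma 8, (5), (9) and $\varepsilon\le\varrho$,

$$\|D_i-D_j\|_{x_i,|x_i-x_j|}\le4\eta\qquad(i\ne j).$$

For $i\ge2$, let $x_{i'}$ be a nearest point to $x_i$ among $x_1,\dots,x_{i-1}$, and put $\ell_i=|x_i-x_{i'}|$. There is a $5\eta$-admissible field $W_i$ with
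$$|W_i(x_i)-(D_i-D_{i'})|\le5\eta\ell_i.$$
Composing $W_i$ with the radial retraction onto the ball of radius $2b$ preserves both properties. So we may assume $|W_i|\le2b$.

Let $I_1=\emptyset$ and $I_i=I_{i'}\cup\{i\}$, and set
$$\xi_i=D_i-\sum_{j\in I_i}W_j(x_i).$$
Lemma 8 and admissibility give $\xi_i\in F(x_i)$. In particular, $F$ has nonempty values. Moreover,

$$\xi_i-\xi_{i'}=\big(D_i-D_{i'}-W_i(x_i)\big)-\sum_{j\in I_{i'}}\big(W_j(x_i)-W_j(x_{i'})\big),$$

so $|\xi_i-\xi_{i'}|\le5N\eta\ell_i$.

For $j<i$ we have $\ell_i\le|x_i-x_j|$ and $|x_{i'}-x_j|\le2|x_i-x_j|$. Hence the Lipschitz constant $L_i$ of this selection on the first $i$ points satisfies $L_i\le5N\eta+2L_{i-1}$. Thus $L_m\le5N2^N\eta$.

By (F), $F$ has a selection $\xi$ on $U$ with Lipschitz constant at most $5N2^NC_n\eta$. Extend it to $B$ by continuity and put $X=X^0+\xi$. The definition of $F$ gives (4), and (8) gives (3) for any $\delta<\min(\delta_1,\eta)$. ∎

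**Corollary 9.** Let $f$ be definable near $B$, with the regularity of $\mathcal T_\nu$. Let $\gamma=1/(1+\nu)$ and $\eta>0$. There is $\delta>0$ such that, for small $\varepsilon$, some field $X$ with Lipschitz constant bounded independently of $\varepsilon$ satisfies (3) and

$$\langle g,X(x)\rangle\ge f(x)-\eta(|f(x)|+\varepsilon)\tag{10}$$

whenever $x\in\operatorname{int}B$, $f(x)\le\varepsilon$ and $g\in\partial f(x)$.

*Proof.* We first remove the term $\varrho|\nabla f|$ from the lower bound in (4). If $\nu=0$, it is already $O(\varepsilon)$. If $\nu>0$, put
$$h=\nabla f*\phi_\varrho,\qquad Y=\frac{\varrho\,h}{\max(|h|,\varrho^\nu)}.$$
We have $|h-\nabla f|\le C\varrho^\nu$ and $\operatorname{Lip}h\le C\varrho^{\nu-1}$. Since $\varrho^{1+\nu}=\varepsilon$, it follows that
$$|Y|\le\varrho,\qquad\operatorname{Lip}Y\le C,\qquad\langle\nabla f,Y\rangle\ge\varrho|\nabla f|-C\varepsilon.$$
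Replace $X$ by $X+\eta Y$.

After rescaling $\eta$ and decreasing $\delta$, in both cases we have (3) and
$$\langle\nabla f,X\rangle\ge q(|f|)f-\eta(|f|+\varepsilon)\quad\text{on }U.$$
The set $B\setminus U$ is null, and both $X$ and the right side are continuous. So the inequality passes to all Clarke subgradients. Finally, $q(|f|)f\ge f$ wherever $f\le\varepsilon$. ∎

## 4. Descent over windows

Given small $\eta>0$ and an integer $k$, write $l=\lceil(1+\eta)k\rceil$ and $T=l-k$.

**Lemma 10.** Let $E_k\downarrow0$, $u_k\ge0$, $\beta\in[0,1]$ and $\kappa,c,C_0>0$, with $c>2\kappa$ if $\beta=1$. Assume:

(a) $E_k-E_{k+1}\ge ck^{-\beta}u_k^2$ for large $k$.

(b) For each small $\eta>0$ there are $\delta,C>0$ such that, for large $k$ with $E_k>0$,
$$E_l\le(\kappa+C_0\eta)m+C_0\eta E_k+CE_k^\delta k^{-\beta}\sqrt m,\qquad\text{where } m=\frac1T\sum_{k\le i<l}u_i^2.$$

Then, for some $p>1+\beta$, we have $E_k=O(k^{-p})$ and $\sum_{i\ge k}u_i=O(k^{-(p-1-\beta)/2})$.

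*Proof.* Choose $p_0>1+\beta$, with $\kappa p_0<c$ if $\beta=1$. Put $\lambda=\lim_k p_0k^{\beta-1}/c$, so that $\kappa\lambda<1$. Fix $\eta$ so small that

$$(\kappa+C_0\eta)(1+\eta)\lambda+C_0\eta<(1+\eta)^{-p_0}.\tag{11}$$

We may assume $\delta<1/2$ in (b). Choose $p\in(1+\beta,p_0)$ with $p(1-2\delta)<1+\beta$. We claim that, for large $k$,

$$E_k\le k^{-p}\qquad\text{or}\qquad E_l\le(1+\eta)^{-p_0}E_k.$$

Suppose both fail for infinitely many $k$. For such $k$, (a) gives
$$cl^{-\beta}Tm\le E_k-E_l\le p_0\eta E_k,$$
so $m/E_k\le p_0l^\beta/(ck)$. Hence $\limsup m/E_k\le(1+\eta)\lambda$. Using $E_k>k^{-p}$, we also get
$$E_k^{\delta-1}k^{-\beta}\sqrt m=O\big(k^{p(1/2-\delta)-(1+\beta)/2}\big)\to0.$$
Dividing (b) by $E_k$ now contradicts (11). This proves the claim.

For large $k$, the claim gives $l^pE_l\le\max(2^p,k^pE_k)$. Iteration and monotonicity yield $E_k=O(k^{-p})$. Finally, (a) and Cauchy–Schwarz give
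$$\sum_{k\le i<2k}u_i=O\big((k^{1+\beta}E_k)^{1/2}\big).$$
Sum this over dyadic blocks. ∎

To verify (b) we use the weight
$$\chi(t)=\min\Big\{1,\ \frac{\operatorname{dist}(t,\mathbb R\setminus(k,l-1))}{\eta T}\Big\}.$$
It is $1/(\eta T)$-Lipschitz. For large $k$, both $\int\chi$ and $\sum_i\chi(i)$ are at least $(1-2\eta)T$.

## 5. Proof of Theorem 1

Let $B$ be a ball whose interior contains the closure of the trajectory. By (C), the energy $E=\frac12|\dot x|^2+f(x)$ satisfies $\dot E=-a|\dot x|^2$. Subtract a constant from $f$ so that $E\downarrow0$. Put

$$E_k=E(k),\qquad u_k^2=\int_k^{k+1}|\dot x|^2,\qquad\gamma=\frac1{1+\nu},\qquad\kappa=\gamma+\frac12.$$

Since $2\kappa=\alpha_\nu$, hypothesis (D) gives (a).

For (b), take $X$ from Corollary 9 with $\varepsilon=E_k$, and put $Q=\langle X(x),\dot x\rangle$. By (3),
$$\Big\langle\frac d{dt}X(x),\dot x\Big\rangle\le(\gamma+\eta)|\dot x|^2\quad\text{almost everywhere.}$$
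On $[k,l]$ we have $f(x)=E-\frac12|\dot x|^2\le\varepsilon$ and $|f(x)|\le\varepsilon+\frac12|\dot x|^2$. So (2) and (10) give

$$E_l+\dot Q\le(\kappa+2\eta)|\dot x|^2+2\eta\varepsilon+a\varepsilon^\delta|\dot x|.$$

Multiply by $\chi$ and integrate. We have $\int_k^l|\dot x|\le T\sqrt m$, and therefore
$$\Big|\int\chi\dot Q\Big|=\Big|\int\dot\chi Q\Big|\le\varepsilon^\delta\sqrt m/\eta.$$
Dividing by $T$ and using $E_l\le\varepsilon$ gives

$$E_l\le(\kappa+2\eta)m+4\eta\varepsilon+\Big(c_2k^{-\beta}+\frac1{\eta T}\Big)\varepsilon^\delta\sqrt m.$$

Since $T\ge\eta k$, this is (b). As $\int_k^{k+1}|\dot x|\le u_k$, Lemma 10 gives finite length, a limit $x^*$, and the decay rates. Since $\liminf|\dot x|=0$, we have $f(x^*)=\lim E=0$.

Suppose $0\notin\partial f(x^*)$. By separation and upper semicontinuity of $\partial f$, some vector $e$ satisfies $\langle e,\ddot x+a\dot x\rangle\le-1$ for almost all large $t$. Since $a\dot x$ is integrable, $\langle e,\dot x\rangle\to-\infty$. This contradicts boundedness. ∎

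## 6. Proof of Theorem 4

### 6.1. An implicit form of the method

Take $s$ so small that $s|\nabla f|\le1$ and $s\|D^2f\|\le\frac12$ on the ball $|y|\le3R+3$. For $|x|\le3R+2$, the contraction $y\mapsto x+s\nabla f(y)$ has a unique fixed point $y(x)$ in that ball. This map is definable and $C^3$, with derivatives bounded uniformly in $s$. Put

$$\Phi(x)=sf(y(x))-\tfrac12|y(x)-x|^2.$$

Differentiation gives $\nabla\Phi(x)=s\nabla f(y(x))$. Thus $\Phi$ is definable and $C^4$, and its derivatives of orders $1$ to $4$ are $O(s)$. Taylor's formula gives
$$sf\le\Phi\le sf+O(s^2).$$
At a critical point of $\Phi$ we have $y(x)=x$, $\nabla f(x)=0$ and $\Phi(x)=sf(x)$.

Write
$$v_k=x_k-x_{k-1},\quad w_k=v_{k+1}-v_k,\quad G_k=\nabla\Phi(x_k),\quad A_k=D^2\Phi(x_k).$$
If $x_{k-1},x_k,x_{k+1}$ have norm at most $R$, then $y_k=y(x_{k+1})$, and (1) becomes

$$w_k+G_{k+1}=-a_kv_k.\tag{12}$$

### 6.2. A Lyapunov function

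**Lemma 11.** There is $C_*=C_*(f,R)$ such that, for small $s$, the quantity

$$\mathcal E_k=\Phi(x_k)+\tfrac12|v_k|^2+\tfrac12\langle G_k,v_k\rangle+\tfrac16|G_k|^2+\tfrac1{12}\langle A_kv_k,v_k\rangle-C_*s|v_k|^2\langle x_k,v_k\rangle$$

satisfies, as long as the iterates have norm at most $R$,

$$\mathcal E_k\ge\Phi(x_k)+\tfrac1{10}|v_k|^2,\tag{13}$$

$$\mathcal E_k-\mathcal E_{k+1}\ge a_k(1-a_k)|v_k|^2+\tfrac1{24}|w_k|^2+s|v_{k+1}|^4.\tag{14}$$

*Proof.* We have $\frac12|v|^2+\frac12\langle G,v\rangle+\frac16|G|^2\ge\frac18|v|^2$. The last two terms of $\mathcal E_k$ are $O(s|v_k|^2)$. This gives (13).

Let $H_k$ be $\mathcal E_k$ without its last term. Abbreviate $a=a_k$, $v=v_k$, $v'=v_{k+1}$ and $w=w_k$. The corrected trapezoidal rule gives

$$\Phi(x_{k+1})-\Phi(x_k)=\tfrac12\langle G_k+G_{k+1},v'\rangle-\tfrac1{12}\langle(A_{k+1}-A_k)v',v'\rangle+O(s|v'|^4).$$

Since $A_kv'=G_{k+1}-G_k+O(s|v'|^2)$, we also have

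$$\langle A_kv',v'\rangle-\langle A_kv,v\rangle=2\langle G_{k+1}-G_k,w\rangle+O\big(s(|w|^2+|v'|^4)\big).$$

Hence, up to an error of at most $C_1s(|w|^2+|v'|^4)$, the difference $H_{k+1}-H_k$ equals

$$\langle G_{k+1}+w,\ v'+\tfrac16G_{k+1}\rangle-\tfrac13|w|^2-\tfrac16|G_k-w|^2.$$

By (12), the inner product equals
$$-a\big(1-\tfrac a6\big)|v|^2-\tfrac56a\langle v,w\rangle\le-a\big(1-\tfrac{31}{36}a\big)|v|^2+\tfrac14|w|^2.$$
Therefore

$$H_{k+1}-H_k\le-a(1-a)|v|^2-\tfrac1{12}|w|^2+C_1s(|w|^2+|v'|^4).$$

We absorb the quartic error by a discrete Gagliardo–Nirenberg argument. Put $J_k=|v_k|^2\langle x_k,v_k\rangle$. Using $|w|\le4R$,

$$\begin{aligned}J_{k+1}-J_k&=|v'|^4+\langle x_k,|v'|^2v'-|v|^2v\rangle\\&\ge|v'|^4-3R(|v'|+|w|)^2|w|\\&\ge\tfrac12|v'|^4-42R^2|w|^2.\end{aligned}$$

Taking $C_*=2(C_1+1)$, and then $s$ small, gives (14). ∎

### 6.3. Convergence

Fix $s$. By Lemma 11, $\mathcal E_k$ converges and $v_k\to0$. Subtract a constant from $f$ so that $\mathcal E_k\downarrow0$. We apply Lemma 10 with $E_k=\mathcal E_k$, $u_k=|v_k|$ and $\kappa=1$. Since $a_k\to0$, (14) and (D) give (a).

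For (b), take $X$ from Corollary 9 for $\Phi$ on the ball of radius $R+1$, with $\nu=1$ and $\varepsilon=\mathcal E_k$. Put $Q_i=\langle X(x_i),v_i\rangle$. By (12),

$$Q_{i+1}-Q_i=\langle X(x_{i+1})-X(x_i),v_{i+1}-w_i\rangle-\langle X(x_{i+1}),G_{i+1}+a_iv_i\rangle.\tag{15}$$

Let $K_i=\mathcal E_i-\Phi(x_i)\ge0$. For $k\le i<l$, (10) gives
$$\langle X(x_{i+1}),G_{i+1}\rangle\ge\mathcal E_l-(1+\eta)K_{i+1}-2\eta\varepsilon.$$
We have $A_{i+1}v_{i+1}=G_{i+1}-G_i+O(|v_{i+1}|^2)$ and $v_i\to0$. So, for large $i$,
$$K_{i+1}\le(\tfrac12+\eta)|v_{i+1}|^2+C_\eta(|G_i|^2+|G_{i+1}|^2).$$

Insert these bounds into (15). Use (3), the Lipschitz bound on $X$, and $|v_{i+1}|^2\le(1+\eta)|v_i|^2+C_\eta|w_i|^2$. With an absolute constant $C_0$, we obtain

$$\mathcal E_l+Q_{i+1}-Q_i\le(1+C_0\eta)|v_i|^2+2\eta\varepsilon+a_i\varepsilon^\delta|v_i|+C_\eta\big(|w_i|^2+|G_i|^2+|G_{i+1}|^2\big).\tag{16}$$

Once $a_i\le\frac12$, (12) and (14) give $|G_{i+1}|^2\le48(\mathcal E_i-\mathcal E_{i+1})$. The last term of (16), summed over $k<i<l$, is therefore at most $120C_\eta\varepsilon$. For large $k$ this is at most $\eta T\varepsilon$.

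Multiply (16) by $\chi(i)$ and sum. Since $\chi(k)=\chi(l-1)=0$, summation by parts gives
$$\Big|\sum_i\chi(i)(Q_{i+1}-Q_i)\Big|\le\varepsilon^\delta\sqrt m/\eta.$$
Dividing by $T$ yields (b), as in Section 5.

Lemma 10 gives finite length and a limit $x^*$. By (12), $\nabla\Phi(x^*)=0$, so $\nabla f(x^*)=0$. Also $sf(x^*)=\Phi(x^*)=\lim\mathcal E_k=0$. Hence
$$s\big(f(x_k)-f(x^*)\big)\le\Phi(x_k)\le\mathcal E_k=O(k^{-p}).$$

### 6.4. Boundedness for coercive $f$

Let $x_{-1}=x_0$. Choose $R$ so that $\{f\le f(x_0)+1\}$ lies in the ball of radius $R-1$. If $|x_i|\le R$ for all $i\le k$, Lemma 11 gives
$$sf(x_k)+\tfrac1{10}|v_k|^2\le\mathcal E_0=sf(x_0)+O(s^2).$$
For small $s$, independently of $k$, this forces $|x_k|\le R-1$ and $|v_k|=O(\sqrt s)$. Then (1) gives $|x_{k+1}|\le R$. Induction completes the proof of Theorem 4. ∎

**Remark 12.** Smallness of $s\operatorname{Lip}(\nabla f)$ alone is not enough. Take $s=1$ and $\theta=2\pi/N$ with $N$ large. In $\mathbb C=\mathbb R^2$, put
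$$\bar x_k=e^{ik\theta},\qquad\bar y_k=2\bar x_k-\bar x_{k-1},\qquad g_k=\bar y_k-\bar x_{k+1}.$$
Then $|g_k|\le\theta^2$, and distinct points $\bar y_k$ are at least $\theta/2$ apart.

Let $f$ be the sum of the $N$ functions $\langle g_k,y-\bar y_k\rangle+\frac\theta2|y-\bar y_k|^2$, each multiplied by a rescaled semialgebraic $C^4$ cutoff of radius $\theta/4$ about $\bar y_k$. Then $\operatorname{Lip}(\nabla f)=O(\theta)$.

Near the cycle, the error $e_k=x_k-\bar x_k$ satisfies
$$e_{k+1}=(1-\theta)(2e_k-e_{k-1}-a_kv_k).$$
The characteristic roots have modulus $\sqrt{1-\theta}<1$. So if $e_{-1}=e_0=0$ and $a_k=3/(k+k_0)$ with $k_0$ large, the iterates stay near the cycle and do not converge.

## 7. Proof of Theorem 2

### The case $\alpha\le1$

Take $f=(|x|^2-1)^2$ on $\mathbb R^2$, with initial energy below $1$ and nonzero angular momentum. Then $|x|$ stays between positive constants. For the polar angle $\theta$, the quantity $t^\alpha|x|^2\dot\theta$ is a nonzero constant. Hence $|\theta|\to\infty$.

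### The case $1<\alpha<\alpha_\nu$

As in the examples of [LS1] and [M], a transverse oscillation pushes the trajectory along a curve. To make the push persist around a closed curve, we let the oscillation take place on a compact Sol manifold.

**The manifold.** Put
$$b=\frac2{1+\nu},\qquad c=1+b-\alpha>0,\qquad\sigma=\sqrt{(\alpha-1)/c}.$$
Let $S$ be the mapping torus of a hyperbolic automorphism of the two-torus with positive eigenvalues. In eigencoordinates $\varphi,\psi$ and a suitably scaled suspension coordinate $\tau$, it carries the analytic metric
$$d\tau^2+e^{2c\tau}d\varphi^2+e^{-2c\tau}d\psi^2.$$
The function $\tau$ is defined modulo a period. The fields $e_1=\partial_\tau$ and $e_2=e^{-c\tau}\partial_\varphi$ are globally defined.

By [Na], a compact analytic Riemannian manifold has an analytic isometric embedding in Euclidean space. Wrapping each coordinate around a large circle gives such an embedding $\Gamma:S\to\mathbb R^d$ with $|\Gamma|$ constant. Let $\Omega(\tau)$ be a unit-speed circle centred at $0\in\mathbb R^2$ whose length is the period of $\tau$. Define

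$$\Psi(u,\omega)=\big(u,\ u\Gamma(\omega),\ \sqrt{1-u^2}\,\Omega(\tau(\omega))\big),\qquad(u,\omega)\in(-1,1)\times S.$$

For $u>0$, the induced metric has the form
$$M(u)\,du^2+d\tau^2+u^2e^{2c\tau}d\varphi^2+u^2e^{-2c\tau}d\psi^2.$$

**The curves.** Consider the curves $x(t)=\Psi(u(t),\omega(t))$ given by

$$u=t^{-b},\qquad\dot\tau=1/t,\qquad ue^{c\tau}\dot\varphi=\sigma/t,\qquad\dot\psi=0.$$

One of them passes through each point with $0<u<1$. Each is bounded and has a circle as its limit set.

Put $F=\ddot x+\frac\alpha t\dot x$. Lagrange's formula for the tangential acceleration gives $\langle F,\partial_\psi\Psi\rangle=0$ and

$$\langle F,\partial_\tau\Psi\rangle=\frac{\alpha-1-c\sigma^2}{t^2}=0,\qquad\langle F,\partial_\varphi\Psi\rangle=t^{-\alpha}\frac d{dt}\big(\sigma t^{\alpha-1-b}e^{c\tau}\big)=0.\tag{17}$$

It also shows that
$$\langle F,\partial_u\Psi\rangle=t^{-\alpha}\frac d{dt}(t^\alpha M\dot u)-\tfrac12M'\dot u^2-\frac{\sigma^2}{t^2u}$$
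depends only on $u$.

Along these curves, $\frac d{dt}=\frac1{tu}D$ with $D=-bu^2\partial_u+ue_1+\sigma e_2$. Since $e_2\tau=0$, we have $D\Psi=uY$ with $Y$ analytic on $(-1,1)\times S$. Thus $\dot x=Y/t$. Using $t^{-2}=u^{1+\nu}$,

$$F=u^\nu Z,\qquad Z=(\alpha-1)uY+DY.$$

The map $Z$ is analytic. Its $\mathbb R^2$-component is divisible by $u$, because the $\mathbb R^2$-component of $Y$ at $u=0$ is $\Omega'(\tau)$. Write
$$\mu(u)=\langle Z,\partial_u\Psi\rangle,\qquad V(u)=-\int_0^ur^\nu\mu(r)\,dr.$$
Then $V$ is $u^{1+\nu}$ times an analytic function.

**The potential.** Write $x=(u,z,y)\in\mathbb R\times\mathbb R^d\times\mathbb R^2$. When $z/u$ lies in a tubular neighbourhood $\mathcal N$ of $\Gamma(S)$, let $\Gamma(\omega)$ be its nearest point on $\Gamma(S)$.

Let $\zeta$ be a subanalytic $C^2$ cutoff, compactly supported in $(-1,1)\times\mathcal N$ and equal to $1$ near $[-\frac12,\frac12]\times\Gamma(S)$. Put $f=0$ for $u\le0$, and for $u>0$ put

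$$f(x)=\zeta(u,z/u)\Big(V(u)-u^\nu\big\langle Z(u,\omega),\,x-\Psi(u,\omega)\big\rangle\Big).$$

At $x=\Psi(u,\omega)$ with $0<u\le\frac12$, (17) and the definition of $V$ give $\nabla f=-u^\nu Z=-F$. So our curves solve (2) for large $t$.

It remains to check that $f\in\mathcal T_\nu$. By the divisibility noted above, $f=u^{1+\nu}h(u,z/u,y)$ for $u>0$. Here $h$ is $C^2$, affine in $y$, and compactly supported in its first two arguments. Hence, on bounded sets,
$$|f|\le Cu^{1+\nu},\qquad|\nabla f|\le Cu^\nu,\qquad\|D^2f\|\le Cu^{\nu-1}.$$
For $\nu=0$, this makes $f$ locally Lipschitz. For $\nu>0$ it makes $\nabla f$ locally $\nu$-Hölder: for two points whose larger first coordinate is $u$, use the gradient bound if they are at least $u/2$ apart, and the Hessian bound otherwise.

Finally, $f$ is definable using restricted analytic functions and real powers, which generate a polynomially bounded o-minimal structure [DM].

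### The case $\alpha=\alpha_\nu$

Take $f=|x|^{1+\nu}$ on $\mathbb R$, with positive initial energy $E$. The solution is bounded, and $\dot E\ge-2\alpha E/t$ keeps $E$ positive.

For $Q=x\dot x/(1+\nu)$ we have $|Q|\le CE$ and
$$\dot Q=\tfrac\alpha2\dot x^2-E-\tfrac\alpha tQ.$$
Thus $W=E+2Q/t$ satisfies $W\sim E$ and $\dot W=(-2/t+O(t^{-2}))W$. It follows that $E\ge c_0t^{-2}$ for some $c_0>0$.

Since
$$|\dot x|\ge\frac{\dot x^2}{\sqrt{2E}}=-\frac t\alpha\frac d{dt}\sqrt{2E},$$
we obtain $\int_t^\infty|\dot x|\ge\sqrt{2c_0}/\alpha$ for every large $t$. The length is therefore infinite. ∎
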